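\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\kk{{\mathfrak k}}
\newcommand\DD{{\mathcal D}}
\newcommand\hn{\widehat\nabla}
\newcommand\SU{\operatorname{\sf SU}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\Ric{\operatorname{Ric}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonnegatively curved metrics close to products]
{Nonnegatively curved metrics close to Riemannian products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 53C21; Secondary: 53C20; 53C24}

\begin{abstract}
We consider metrics of nonnegative sectional curvature near a Riemannian
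product of two closed manifolds with vanishing first Betti numbers. If the
Killing fields of one factor commute, we show that every such metric is
obtained from a product metric by twisting with commuting Killing fields of the
two factors. This holds in a $C^2$-neighborhood and, for fixed dimension and a
fixed upper curvature bound, in a Gromov--Hausdorff neighborhood. The
hypothesis on the Killing fields is sharp. It follows that a product can be
approximated in either sense by positively curved metrics only if $\SU(2)$ acts
isometrically and nontrivially on both factors. We also find open sets of
nonnegatively curved metrics all of which have a large torus of isometries.
\end{abstract}

\maketitle

\section{Introduction}

Taking products is the most elementary way to build manifolds of nonnegative
sectional curvature. A product metric is far from being positively curved,
since every mixed plane, spanned by one vector from each factor, is flat. It is
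an old problem, going back to Hopf's question about $S^2\times S^2$, to find
out how a product metric can be perturbed without creating negative curvature,
and whether its flat planes can be removed in this way.

Berger~\cite{B} observed that if the first variation of curvature is
nonnegative on all mixed planes of a closed product, then it vanishes on them.
Bourguignon, Deschamps and Sentenac~\cite{BDS} studied the higher variations.
For products without Killing fields they excluded real analytic deformations to
positive curvature.

Killing fields make the problem more delicate, because one can shrink the
orbits of a diagonal group action as in Cheeger's construction~\cite{Ch}. For
abelian groups this gives metrics in which every vector still lies in a flat
plane, see Spatzier and Strake~\cite{SS}. For nonabelian groups many flat
planes disappear. Such metrics are the starting point of the construction of
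positive curvature on $S^2\times S^2$ by Brendle and Hung~\cite{BH}, and on
further products of spheres in \cite{LP,Wu}.

Burago and Qiu~\cite{BQ} ask which product metrics can be approximated by
positively curved ones. They show that the product of two unit $2$-spheres can.
For another class of product metrics on $S^2\times S^2$ they prove that every
sufficiently $C^{12}$-close metric of nonnegative curvature is again a product.
The examples above show that a different conclusion is needed when both factors
carry Killing fields.

In the present article we treat products $M_1\times M_2$ in all dimensions,
assuming only that the first Betti numbers vanish and that the Killing fields
of \emph{one} factor commute. We prove that every nearby metric of nonnegative
curvature is a \emph{torus twist}: up to a diffeomorphism, its inverse is the
inverse of a product metric plus a sum of symmetric products
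$\xi_k\cdot\eta_k$, where the $\xi_k$ and the $\eta_k$ are commuting Killing
fields of the two factors. Here ``nearby'' may refer to the $C^2$-topology, or
to the Gromov--Hausdorff topology on manifolds of the same dimension with a
fixed upper curvature bound, see Theorem~\ref{ThmMain}. Hence a product is a
limit of positively curved metrics, in either sense, only if both factors have
noncommuting Killing fields. In the last section we show that the hypothesis
cannot be weakened. We also show that continuous symmetry can be stable under
perturbation within nonnegative curvature.

The proof rests on an integral formula for the curvature of mixed planes,
written in terms of the inverse metric. Apart from quadratic terms, it contains
a cubic term in which a Lie bracket on $M_1$ is multiplied by a Lie bracket on
$M_2$. This term is responsible for the gain of curvature in Cheeger's
construction, and our hypothesis makes it negligible. An elliptic estimate then
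reduces the theorem to a linear problem on the product.

\section{Preliminaries}\label{Prelim}

Let $(M_1,g_1)$ and $(M_2,g_2)$ be closed connected Riemannian manifolds of
positive dimension whose first Betti numbers vanish. Let $M=M_1\times M_2$,
$n=\dim M$ and $g_0=g_1+g_2$. Note that $n\ge4$. Let $\kk_i$ be the Lie algebra
of Killing fields of $g_i$, so that $\kk=\kk_1\oplus\kk_2$ is that of $g_0$. We
write $(x,y)$ for points of $M$, and $\alpha$ and $\beta$ for covectors of
$M_1$ and $M_2$, respectively. All metrics are smooth.

We describe a metric $g$ on $M$ by its inverse $G$, an inner product on $T^*M$,
and write
\[
G(\alpha+\beta,\alpha+\beta)=A(\alpha,\alpha)+2B(\alpha,\beta)+C(\beta,\beta).
\]
The inverse of $g_0$ is $G_0$, and $H=G-G_0$. We call $g$ a \emph{torus twist}
if $A$ depends only on $x$, $C$ depends only on $y$, and
\[
B=\sum_k\xi_k\otimes\eta_k,
\]
where the $\xi_k$ are commuting Killing fields of $(M_1,A^{-1})$ and the
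$\eta_k$ are commuting Killing fields of $(M_2,C^{-1})$. All these fields are
then Killing fields of~$g$. Product metrics are the case $B=0$.

We recall Cheeger's construction, see \cite{Ch} and \cite[Section~2]{Z}. Let a
Lie group with a biinvariant metric act isometrically on a nonnegatively curved
manifold with inverse metric $G$, and let $m$ be the moment map of the action
on the cotangent bundle. Then $G+t|m|^2$ defines a metric of nonnegative
curvature for all $t>0$. In this metric, the plane dual to two covectors
$\theta,\tilde\theta$ has positive curvature whenever
$[m(\theta),m(\tilde\theta)]\ne0$. For a torus twist we have
\begin{equation}\label{EqTwist}
G=\Big(A-\sum_k\xi_k^2\Big)+\Big(C-\sum_k\eta_k^2\Big)+\sum_k(\xi_k+\eta_k)^2.
\end{equation}
Thus it has nonnegative curvature if $A^{-1}$ and $C^{-1}$ are positively
curved and the fields $\xi_k,\eta_k$ are sufficiently small.

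\emph{Notation:} Unless stated otherwise, $\nabla$, $\dv$, traces, norms and
integrals refer to $g_0$, which we use to identify vectors and covectors.
Subscripts $x$ and $y$ indicate partial operators. The symbols $\sharp$,
$\nabla^g$ and $R$ refer to $g$. We write $\|\cdot\|$ for the $L^2$-norm and
$\|\cdot\|_k$ for the norm of $W^{k,2}$. For a vector field $V$ we put
$2DV=L_Vg_0$. A section $F$ of $S^pTM_1\otimes S^qTM_2$ is viewed as a
polynomial in $(\alpha,\beta)$, and we put $D_1F=\nabla_\alpha F$ and
$D_2F=\nabla_\beta F$. The operators $D_1$ and $D_2$ commute. A prime denotes
the object obtained by interchanging the roles of the two factors.

We will use the decomposition of Berger and Ebin~\cite{BE}. On a closed
manifold, a symmetric $2$-tensor in $L^2$ which is orthogonal to all smooth
divergence free ones equals $DV$ for a unique vector field $V\in W^{1,2}$
orthogonal to the Killing fields, and $V$ depends continuously on the tensor.
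Moreover, the divergences of smooth symmetric $2$-tensors are exactly the
smooth vector fields orthogonal to the Killing fields. We also need the
Cheeger--Gromov convergence theorem.

\begin{theorem}{\rm\cite{GW,P}}\label{ThmCG}
Let $(Z_j,h_j)$ be closed connected Riemannian $n$-manifolds with uniformly
bounded sectional curvature which converge in the Gromov--Hausdorff topology to
a closed Riemannian $n$-manifold $(Z,h)$. Then for large $j$ there are
diffeomorphisms $F_j\colon Z\to Z_j$ such that $F_j^*h_j\to h$ in $C^{1,1/2}$.
\end{theorem}

The following is a version of Ebin's slice theorem~\cite{E}.

\begin{lemma}\label{LmGauge}
For every $G$ in a $C^{1,1/2}$-neighborhood of $G_0$ there is a smooth
diffeomorphism $\psi$ of $M$ with $\dv\psi_*G=0$. It depends continuously on
$G$ as an element of $C^{2,1/2}$, and it is the identity if $\dv G=0$.
\end{lemma}

\begin{proof}
Put $\psi=\exp^{g_0}V$ for a small vector field $V\in C^{2,1/2}$ orthogonal to
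$\kk$. For $\zeta\in\kk$, consider
$d\psi^{-1}\big((\dv\psi_*G-\zeta)\circ\psi\big)$. This is a smooth function of
$\zeta$, the $1$-jet of $G$ and the $2$-jet of $V$, so it defines a smooth map
into $C^{0,1/2}$. Its derivative in $(V,\zeta)$ at $G=G_0$, $V=\zeta=0$ is the
isomorphism $(V,\zeta)\mapsto2\dv DV-\zeta$. The implicit function theorem
gives a locally unique solution of $\dv\psi_*G=\zeta$. Since a divergence is
orthogonal to $\kk$, we have $\zeta=0$. The system is elliptic in $V$, hence
$V$ is smooth.
\end{proof}

\section{Curvature of mixed planes}\label{Mixed}

In this section $g$ is any metric which is $C^1$-close to $g_0$. For
$\beta\in T_y^*M_2$ we regard $B(\cdot,\beta)$ as a vector field on
$M_1\times\{y\}$, and for $\alpha\in T^*_xM_1$ we regard $B(\alpha,\cdot)$ as a
vector field on $\{x\}\times M_2$. We define sections of
$TM_2\otimes TM_1\otimes TM_1$ by
\begin{gather*}
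P(\beta)=(d_yA)(C\beta),\qquad S(\beta)=L_{B(\cdot,\beta)}A,\qquad \Pi=P+S,\\
T(\beta;\alpha,\tilde\alpha)=\beta\big([B(\alpha,\cdot),B(\tilde\alpha,\cdot)]\big).
\end{gather*}
The tensors $P,S,\Pi$ are symmetric and $T$ is skew in the last two arguments.
Define a vector $\Theta=\Theta(\alpha,\beta)\in TM$ by
\begin{equation}\label{EqTheta}
2\tilde\alpha(\Theta)=(T-\Pi)(\beta;\alpha,\tilde\alpha),\qquad
2\tilde\beta(\Theta)=(\Pi'-T')(\alpha;\beta,\tilde\beta).
\end{equation}
For arbitrary vector fields $\xi_i$ on $M_1$ and $\eta_i$ on $M_2$, set
\begin{equation}\label{EqPsi}
\Psi(\xi_1\otimes\eta_1,\xi_2\otimes\eta_2,\xi_3\otimes\eta_3)
=\alpha(\xi_1)\,\alpha([\xi_2,\xi_3])\,\beta(\eta_2)\,\beta([\eta_3,\eta_1]).
\end{equation}
Writing this in coordinates, we see that $\Psi$ extends to a trilinear
differential operator on sections of $TM_1\otimes TM_2$. Each of its terms
contains one $x$-derivative and one $y$-derivative.

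Let $\hn$ be the following connection on $TM_1\oplus TM_2$. On $TM_1$ it is the
Levi-Civita connection of $A(\cdot,y)^{-1}$ in the $x$-directions and the
ordinary derivative in the $y$-directions. On $TM_2$ it is defined
symmetrically. Given $\alpha$ and $\beta$, we write
\[
X=\alpha^\sharp=X_1+X_2,\qquad Y=\beta^\sharp=Y_1+Y_2,
\]
where $X_1=A\alpha$, $X_2=B(\alpha,\cdot)$, $Y_1=B(\cdot,\beta)$ and
$Y_2=C\beta$. Let $\theta\in T^*M_1$ be the covector
$U\mapsto(\hn_UB)(\alpha,\beta)$. We compute
\[
K=K(\alpha,\beta)=g(R(X,Y)Y,X).
\]

\begin{lemma}\label{LmK}
For unit covectors $\alpha,\beta$ we have
\[
K=E+E'+\Psi(B,B,B)-3g(\Theta,\Theta)+O(|B||P||P'|),
\]
where
\[
E=\big(\tfrac12\hn_Y\Pi+\tfrac14\hn_{Y_1}P-\tfrac14\hn_{Y_2}S\big)(\beta;\alpha,\alpha)
+\big(\tfrac12S-\tfrac32\Pi\big)(\beta;\alpha,\theta).
\]
In particular, $K=0$ for every torus twist.
\end{lemma}

\begin{proof}
We work at a point $(x_0,y_0)$. Choose functions $f$ on $M_1$ and $h$ on $M_2$
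with $df=\alpha$ and $dh=\beta$ there, whose Hessians with respect to
$A(\cdot,y_0)^{-1}$ and $C(x_0,\cdot)^{-1}$ vanish at the point. Extend $X$ and
$Y$ as $df^\sharp$ and $dh^\sharp$, and put
\[
e=\tfrac12A(df,df),\qquad e'=\tfrac12C(dh,dh),\qquad u=B(df,dh).
\]
At the point we have $d_xe=0$, $d_ye'=0$ and $d_xu=\theta$. Since $X$ and $Y$
are gradients,
\begin{equation}\label{EqGrad}
\nabla^g_XX=de^\sharp,\qquad\nabla^g_YY=(de')^\sharp,\qquad
\nabla^g_XY+\nabla^g_YX=du^\sharp.
\end{equation}
Inserting this into the definition of $R$ gives the formula of Micheli, Michor
and Mumford~\cite{MMM},
\begin{multline}\label{EqMMM}
K=YYe+XXe'-\tfrac12(XY+YX)u-G(de,de')\\
+\tfrac14G(du,du)-\tfrac34g([X,Y],[X,Y]).
\end{multline}
The fourth term is $O(|B||P||P'|)$ at the point.

Abbreviate $P(dh;df,df)$ by $P$, and similarly for the other tensors. Near the
point we have $P=2Y_2e$ and $S=2Y_1e-2X_1u$. Hence $Ye=\frac12\Pi+X_1u$, and
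symmetrically $Xe'=\frac12\Pi'+Y_2u$. The sum of the first three terms of
\eqref{EqMMM} is therefore
\begin{multline*}
\tfrac12Y\Pi+\tfrac12X\Pi'+\tfrac12(Y_2X_1+X_1Y_2)u\\
+\tfrac12\big([Y_1,X_1]+[X_2,Y_2]\big)u-\tfrac12(Y_1X_2+X_2Y_1)u.
\end{multline*}
Here we substitute
\begin{align*}
Y_2X_1u&=\tfrac12Y_1P-\tfrac12Y_2S+[Y_2,Y_1]e,\\
[Y_1,X_1]u&=S(dh;df,d_xu)+A(d_xu,d_xu),
\end{align*}
and the primed versions. Since $d_xe=0$ at the point,
$[Y_2,Y_1]e=O(|B||P||P'|)$ there.

Next we have
\begin{equation}\label{EqBracket}
[X,Y]=(d_yu-d_xu)^\sharp+2\Theta.
\end{equation}
Indeed, $[X,Y]+(d_xu-d_yu)^\sharp$ maps a function $\tilde f$ on $M_1$ to
\[
A(df,d_xY_1\tilde f)+A(d\tilde f,d_xY_1f)-Y\big(A(df,d\tilde f)\big)
+[X_2,B(d\tilde f,\cdot)]h,
\]
which is $(T-\Pi)(dh;df,d\tilde f)$. Functions on $M_2$ are treated
symmetrically. Thus the last two terms of \eqref{EqMMM} add up to
\begin{multline*}
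-\tfrac12A(d_xu,d_xu)-\tfrac12C(d_yu,d_yu)+2B(d_xu,d_yu)-3g(\Theta,\Theta)\\
+\tfrac32(T-\Pi)(dh;df,d_xu)+\tfrac32(T'-\Pi')(df;dh,d_yu).
\end{multline*}
Collecting terms, we obtain the assertion with
\begin{equation}\label{EqCubic}
-\tfrac12(Y_1X_2+X_2Y_1)u+2B(d_xu,d_yu)+\tfrac32T(dh;df,d_xu)+\tfrac32T'(df;dh,d_yu)
\end{equation}
in place of $\Psi(B,B,B)$. Both expressions depend only on the $2$-jet of $B$,
so to compare them we may assume that $B$ is a finite sum
$\sum\xi_k\otimes\eta_k$. Put $f_k=\xi_kf$, $f_{kl}=\xi_k\xi_lf$, $h_k=\eta_kh$
and $h_{kl}=\eta_k\eta_lh$. Summing over all indices, we have
\begin{align*}
Y_1X_2u&=f_kh_l\,f_{lm}(h_{mk}+h_{km}),\\
X_2Y_1u&=f_kh_l\,(f_{lm}+f_{ml})h_{km},\\
B(d_xu,d_yu)&=f_kh_l\,f_{ml}h_{mk},\\
T(dh;df,d_xu)&=f_kh_l\,f_{ml}(h_{km}-h_{mk}),\\
T'(df;dh,d_yu)&=f_kh_l\,(f_{lm}-f_{ml})h_{mk}.
\end{align*}
Hence \eqref{EqCubic} equals
$f_kh_l(f_{lm}-f_{ml})(h_{mk}-h_{km})=\Psi(B,B,B)$.

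For a torus twist, $P,S,T$, their primed versions and $\Psi(B,B,B)$ all vanish.
\end{proof}

For a section $F$ of $S^2TM_1\otimes S^2TM_2$, such as $K$, let $\tau(F)$ be
its contraction with $A^{-1}\otimes C^{-1}$. Let $\mu$ be the product of the
volume densities of $A^{-1}$ and $C^{-1}$.

\begin{lemma}\label{LmIntegral}
If traces and norms are taken with respect to $A$ and $C$, then
\begin{multline*}
\int\tau(K)\,\mu=\frac14\int\big(|\tr\Pi|^2-|\Pi|^2+|\tr\Pi'|^2-|\Pi'|^2-3|T|^2-3|T'|^2\big)\mu\\
+\int\tau(\Psi(B,B,B))\,\mu+O\Big(\|B\|_{C^0}\big(\|P\|^2+\|P'\|^2+\|\Theta\|^2\big)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
The logarithmic derivative of the volume density of $A^{-1}$ in the direction
$C\beta$ is $-\frac12\tr P(\beta)$. With respect to $A^{-1}$, the symmetrized
covariant derivative of $B(\cdot,\beta)$ is $-\frac12S(\beta)$ and its
divergence is $-\frac12\tr S(\beta)$. Integrating by parts in the first two
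cases, we find for any section $F$ of $TM_2\otimes S^2TM_1$ that
\begin{align*}
\int\tau(\hn_{Y_2}F)\,\mu&=\int\big(\langle F,P\rangle+\tfrac12\langle\tr F,\tr P\rangle\big)\mu,\\
\int\tau(\hn_{Y_1}F)\,\mu&=\int\big(\tfrac12\langle\tr F,\tr S\rangle+O(|B||P'||F|)\big)\mu,\\
\tau\big(F(\beta;\alpha,\theta)\big)&=-\tfrac12\langle F,S\rangle.
\end{align*}
Up to the stated error, $\int\tau(E)\mu$ is therefore the integral of
\begin{multline*}
\tfrac12\langle\Pi,P\rangle+\tfrac14|\tr\Pi|^2+\tfrac18\langle\tr P,\tr S\rangle
-\tfrac14\langle S,P\rangle-\tfrac18\langle\tr S,\tr P\rangle\\
-\tfrac14|S|^2+\tfrac34\langle\Pi,S\rangle
=\tfrac12|\Pi|^2+\tfrac14|\tr\Pi|^2.
\end{multline*}
The same holds for $E'$. Finally, by \eqref{EqTheta},
\[
4\tau(g(\Theta,\Theta))=(1+O(|B|))\big(|\Pi|^2+|T|^2+|\Pi'|^2+|T'|^2\big).\qedhere
\]
\end{proof}

\begin{remark}
For $B=0$, Lemma~\ref{LmIntegral} is Walczak's formula~\cite{Wa} for two
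orthogonal foliations. A cubic term accompanied by a negative square, as in
Lemma~\ref{LmK}, also appears for commuting vectors in the formulas of
Huizenga and Tapp~\cite{HT} and Schwachh\"ofer and Tapp~\cite{ST} for
homogeneous metrics parametrized by their inverses.
\end{remark}

We need one more component of the curvature tensor. For a section $F$ of
$TM_2\otimes S^2TM_1$ and $U\in TM_1$, put
\[
(JF)(\beta;\alpha,U)=(\nabla_\alpha F)(\beta;\alpha,U)-(\nabla_UF)(\beta;\alpha,\alpha).
\]

\begin{lemma}\label{LmOff}
For $\alpha$, $\beta$ and $U\in TM_1$ of unit length we have
\begin{multline*}
g(R(X,Y)X,U)=\tfrac12(J\Pi-\nabla_\alpha T)(\beta;\alpha,U)
+\beta\big([B(\alpha,\cdot),(\nabla_UB)(\alpha,\cdot)]\big)\\
+O\big(\|H\|_{C^1}(|P|+|\Theta|+|\nabla\Theta|)\big).
\end{multline*}
\end{lemma}

\begin{proof}
We keep the notation of the proof of Lemma~\ref{LmK}, and write $\equiv$ for
equality up to the stated error. At the point, the Hessians of $f$ and $h$ with
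respect to $g$ or $g_0$ are $O(\|H\|_{C^1})$. Put $V_1=(d_xu)^\sharp$ and
$V_2=(d_yu)^\sharp$. By \eqref{EqGrad} and \eqref{EqBracket} we have
$\nabla^g_YX=V_1-\Theta$, hence
\[
R(X,Y)X\equiv\nabla^g_XV_1+\nabla^g_{V_1}X-\nabla^g_{V_2}X-\nabla^g_Yde^\sharp-\nabla^g_X\Theta.
\]
Let $W$ be the derivative in the direction $U$ of the $x$-dependent vector
field $X_2$ on $M_2$. In coordinates $x^i$ on $M_1$, with
$u_i=\partial u/\partial x^i$, the sum of the first two terms is dual to
$X(u_i)\,dx^i+u_i\,d(Xx^i)$. Its inner product with $U$ is $UXu-Wu$. The
formula for $\nabla^g_YX$, applied with the covector $d_yu$ in place of
$\beta$, gives $g(\nabla^g_{V_2}X,U)\equiv Wu$. By the symmetry of the Hessian,
$g(\nabla^g_Yde^\sharp,U)\equiv UYe$. Since $Xu-Ye=X_2u-\frac12\Pi$, we obtain
\[
g(R(X,Y)X,U)\equiv-\tfrac12U\Pi+UX_2u-2Wu-g(\nabla^g_X\Theta,U).
\]
From $u=X_2h$ we get $UX_2u-2Wu=[X_2,W]h$. Now use \eqref{EqTheta}.
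\end{proof}

\section{Metrics close to a product}\label{Close}

In this section and the next, $\kk_1$ is abelian. We fix $\Lambda>0$ and
consider a sequence of metrics on $M$ such that
\begin{equation}\label{EqSeq}
0\le\sec\le\Lambda,\qquad\dv G=0,\qquad G\to G_0\ \text{ in }C^1.
\end{equation}
The index of the sequence is suppressed, and constants implied by $\lesssim$ do
not depend on it. Since $\dv H=0$,
\[
2(\Ric_g-\Ric_{g_0})=\Delta H+\nabla^2\tr H+O\big(|H||\nabla^2H|+|\nabla H|+|H|\big).
\]
The operator $H\mapsto\Delta H+\nabla^2\tr H$ is elliptic, so $H$ is bounded in
$W^{2,n}$. It follows that $R$ converges weakly to the curvature tensor of
$g_0$. By the inequalities of H\"older and Sobolev, any tensor $F$ satisfies
\begin{equation}\label{EqHolder}
\big\|\,|F|\,|\nabla^2H|\,\big\|\lesssim\|F\|_1.
\end{equation}

We now measure how far $g$ is from being a torus twist. Let $B_0$ be the
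$L^2$-projection of $B$ onto $\kk_1\otimes\kk_2$, and write
\[
B=B_0+b,\qquad B_0=\sum_k\varepsilon_k\,\xi_k\otimes\eta_k.
\]
Here $k$ runs from $1$ to $\min(\dim\kk_1,\dim\kk_2)$, the $\xi_k\in\kk_1$ and
the $\eta_k\in\kk_2$ are orthonormal, and $\varepsilon_k\ge0$. These data vary
along the sequence, and $\varepsilon_k\to0$. On $y$-dependent tensor fields on
$M_1$ we use the derivative
\[
\DD=d_y+\sum_k\varepsilon_k\,\eta_k^\flat\otimes L_{\xi_k},\qquad
\eta_k^\flat=C^{-1}\eta_k.
\]
It cannot be replaced by $d_y$, since $A$ may oscillate rapidly along the
$\xi_k$. Put
\[
\Phi=\DD A,\qquad s_k=\varepsilon_kL_{\xi_k}A,\qquad
t=\sum_{k,l}\varepsilon_k\varepsilon_l\,\|[\eta_k,\eta_l]\|,
\]
define $\Phi'$ and $s_k'$ symmetrically, and let
\begin{align*}
N_0&=\|\Phi\|+\|\Phi'\|+\|b\|_1+t,\\
N&=\|\Phi\|_1+\|\Phi'\|_1+\|b\|_2+t+\sum_k\big(\|s_k\|+\|s_k'\|\big).
\end{align*}
Then $N_0\to0$. If $N=0$, then $g$ is a torus twist with $B=B_0$. We say that a
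tensor is $o(N)$ if its $L^2$-norm is at most $N$ times a null sequence.

Let $S_b(\beta)=L_{b(\cdot,\beta)}A$ and
$T_0=\sum_{k,l}\varepsilon_k\varepsilon_l[\eta_k,\eta_l]\otimes\xi_k\otimes\xi_l$.
By definition,
\begin{equation}\label{EqRel}
S=S_b+\sum_k\eta_k\otimes s_k,\qquad\Pi=C\Phi+S_b.
\end{equation}
The tensor $S_b+2D_1b$ is a sum of contractions of $b\otimes\nabla H$ and
$H\otimes\nabla b$. Thus \eqref{EqHolder} gives
\begin{equation}\label{EqSb}
S_b+2D_1b=o(N),\qquad\|S_b+2D_1b\|_1\lesssim N_0+o(N).
\end{equation}
The same holds with primes. Since $\kk_1$ is abelian, we also have
\begin{equation}\label{EqT}
\|T-T_0\|_1+\|T'\|_1=o(N),\qquad\|T_0\|_1\lesssim t\lesssim\|T_0\|.
\end{equation}
For the last inequality, note that a torus acting effectively has a free orbit,
so that $\Lambda^2\kk_1$ injects into the sections of $\Lambda^2TM_1$.
Altogether, $\|P\|+\|P'\|+\|\Theta\|_1\lesssim N$.

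For a section $F$ of $TM_2\otimes S^2TM_1$ or of $TM_1\otimes S^2TM_2$, let
\[
q(F)=\|\tr F\|^2-\|F\|^2.
\]

\begin{lemma}\label{LmEnergy}
We have $4\int\tau(K)\,\mu=q(\Pi)+q(\Pi')-3\|T_0\|^2+o(N^2)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{LmIntegral} it suffices to show that
$\int\tau(\Psi(B,B,B))\mu=o(N^2)$. We expand $B=B_0+b$. The terms containing $b$
at least twice contribute $o(1)\|b\|_2^2$. Since the $\xi_k$ commute,
\eqref{EqPsi} shows that $\Psi(\cdot,B_0,B_0)=0$. There remain
\begin{align*}
\Psi(B_0,b,B_0)&=-\sum_{k,l}\varepsilon_k\varepsilon_l\,\alpha(\xi_l)\,\beta([\eta_k,\eta_l])\,(L_{\xi_k}b)(\alpha,\beta),\\
\Psi(B_0,B_0,b)&=-\sum_{k,l}\varepsilon_k\varepsilon_l\,\alpha(\xi_l)\,\beta(\eta_k)\,(L_{\xi_k}L_{\eta_l}b)(\alpha,\beta).
\end{align*}
As $\xi_k$ is central in $\kk$, their sum has the form
$\sum_k\varepsilon_kL_{\xi_k}F_k$ with $F_k=o(N)$. We integrate by parts along
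$\xi_k$. The claim follows because
$\varepsilon_kL_{\xi_k}(A^{-1}\otimes C^{-1}\otimes\mu)=O(|s_k|+|P'|)$.
\end{proof}

Next we show that $\Phi$ controls the tensors $s_k$. This is where the first
Betti numbers enter. Let $\omega_k$ be the exterior derivative of the $1$-form
$g_2(\eta_k,\cdot)$.

\begin{lemma}\label{LmSymmetry}
The following statements and their primed versions hold:
\[
\DD s_k=o(N),\qquad d_y\Phi=\sum_k\omega_k\otimes s_k+o(N),\qquad
\sum_k\|s_k\|^2\lesssim N_0N+o(N^2).
\]
\end{lemma}

\begin{proof}
We have
\[
\DD s_k=\varepsilon_kL_{\xi_k}\Phi-\varepsilon_k\sum_l(\xi_k\eta_l^\flat)\otimes s_l
+\sum_l\varepsilon_k\varepsilon_l\,\eta_l^\flat\otimes L_{[\xi_l,\xi_k]}A.
\]
The first two terms are $o(N)$. The last term vanishes, and in the primed
version it is $O(t\|H\|_{C^1})=o(N)$. This proves the first statement. Now
extend $\DD$ as an exterior derivative in the $y$-variables. In the same way we
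find
\begin{equation}\label{EqDD}
\DD\Phi=\DD\DD A=\sum_kd_y\eta_k^\flat\otimes s_k+o(N)=\sum_k\omega_k\otimes s_k+o(N).
\end{equation}
Since $\DD\Phi=d_y\Phi+o(N)$, the second statement follows.

Put $\sigma=\sum\omega_k\otimes s_k$. We take the $L^2$-product of \eqref{EqDD}
with $\sigma$ and integrate by parts, which gives
\begin{equation}\label{EqSigma}
\|\sigma\|^2\lesssim\|\Phi\|\sum_k\big(\|s_k\|+\|\DD s_k\|\big)+o(N^2)
\lesssim N_0N+o(N^2).
\end{equation}
To bound $\|\sigma\|$ from below, consider the positive semidefinite matrix
$\Gamma_{kl}(y)=\int_{M_1}\langle s_k,s_l\rangle$. Since the $\xi_m$ are
Killing fields of $g_1$,
\[
d\Gamma_{kl}=\int_{M_1}\Big(\langle\DD s_k,s_l\rangle+\langle s_k,\DD s_l\rangle
+\sum_m\varepsilon_m(\xi_m\eta_m^\flat)\langle s_k,s_l\rangle\Big).
\]
This is $o(N^2)$ in $L^1(M_2)$. By the Poincar\'e inequality, so is the
difference between $\Gamma$ and its mean value $\bar\Gamma$. Hence
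\[
\|\sigma\|^2=\sum_{k,l}\bar\Gamma_{kl}\int_{M_2}\langle\omega_k,\omega_l\rangle+o(N^2).
\]
A Killing field of $M_2$ whose dual form is closed is parallel, and therefore
zero, because the first Betti number vanishes. Thus the matrices
$\big(\int\langle\omega_k,\omega_l\rangle\big)$ are uniformly positive
definite, and $\sum\|s_k\|^2\lesssim\|\sigma\|^2+o(N^2)$. Together with
\eqref{EqSigma}, this gives the third statement.
\end{proof}

\begin{lemma}\label{LmLinear}
We have
\begin{gather}
K=\tfrac12D_2\Pi+\tfrac12D_1\Pi'-\tfrac14D_2S_b-\tfrac14D_1S_b'+o(N),\label{EqLinK}\\
g(R(X,Y)X,U)=\tfrac12(J\Pi)(\beta;\alpha,U)+\rho+o(N)\label{EqLinR}
\end{gather}
for $U\in TM_1$, where $\rho=O(t)$ and the trace of $\rho$ in $\alpha$
vanishes. The primed version of \eqref{EqLinR} holds with $\rho'=0$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{LmK}. The tensors $B,\theta,\Theta,P,P'$ tend to zero
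uniformly, and $\Psi(B_0,B_0,B_0)=0$. Hence all terms are $o(N)$, except those
involving derivatives of $\Pi,P,S$ and their primed versions. Moreover
\[
\hn_{Y_1}P-\hn_{Y_2}S=\hn_{Y_1}\Pi-\hn_YS=-\hn_YS+o(N).
\]
Since $\|\Pi\|_1+\|S_b\|_1\lesssim N$, we may replace $\hn_Y$ by $\nabla_\beta$
on these two tensors. By \eqref{EqRel}, it remains to show that
$\beta(\hn_Y\eta_k)s_k$ and $\hn_Ys_k$ are $o(N)$. The first claim holds because
$\beta(\nabla_\beta\eta_k)=0$. For the second, note that
\[
\hn_Ys_k=(\DD s_k)(Y_2)+\nabla_{b(\cdot,\beta)}s_k+o(N)
\]
and $|\nabla s_k|\lesssim\varepsilon_k(1+|\nabla^2H|)$. Now
Lemma~\ref{LmSymmetry} and \eqref{EqHolder} apply. This proves \eqref{EqLinK}.

In Lemma~\ref{LmOff} we may replace $T$ by $T_0$, and $B$ by $B_0$ in the
bracket, at the cost of $o(N)$. Using the Killing equation, we obtain
\eqref{EqLinR} with
\[
\rho=-\tfrac32\sum_{k,l}\varepsilon_k\varepsilon_l\,\beta([\eta_k,\eta_l])\,
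\alpha(\xi_k)\,\langle\nabla_\alpha\xi_l,U\rangle.
\]
Its trace in $\alpha$ vanishes since
$\nabla_{\xi_k}\xi_l=\nabla_{\xi_l}\xi_k$. The primed expression contains the
factor $[\xi_k,\xi_l]=0$.
\end{proof}

\begin{proposition}\label{PropEstimate}
Eventually $N\lesssim N_0$. In particular, $N\to0$.
\end{proposition}

\begin{proof}
The Jacobi operators of $g$ are positive semidefinite and uniformly bounded.
Hence, for unit covectors $\alpha,\beta$,
\[
K^2+|R(X,Y)X|^2+|R(Y,X)Y|^2\lesssim K\lesssim\tau(K).
\]
By Lemma~\ref{LmEnergy}, the left hand sides of \eqref{EqLinK} and
\eqref{EqLinR} therefore have $L^2$-norm $\lesssim N_0+o(N)$. The condition
$\dv G=0$ gives $\dv_xA=-\dv_yb$. Since $\dv_x$ commutes with $L_{\xi_k}$, it
follows that
\[
\dv_x\Phi=-\DD\dv_yb+o(N)=-d_y\dv_yb+o(N).
\]
Combining these facts with \eqref{EqRel}, \eqref{EqSb} and
Lemma~\ref{LmSymmetry}, we see that each of the following tensors has
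$L^2$-norm $\lesssim\sqrt{N_0N}+o(N)$:
\begin{enumerate}
\item[(a)] $d_y\Phi$ and $d_x\Phi'$,
\item[(b)] $\dv_x\Phi+d_y\dv_yb$ and $\dv_y\Phi'+d_x\dv_xb$,
\item[(c)] $J(\Phi-2D_1b)$ and $J'(\Phi'-2D_2b)$,
\item[(d)] $D_2\Phi+D_1\Phi'-2D_1D_2b$.
\end{enumerate}
They define a linear operator which depends only on $g_0$ and has order one in
$(\Phi,\Phi')$ and order two in $b$. We claim that its symbol is injective at
every covector $\zeta=\zeta_1+\zeta_2\ne0$. Let $(\Phi,\Phi',b)$ be in the
kernel of the symbol, obtained by replacing $\nabla$ with $\zeta$.

First assume that $\zeta_1\ne0$ and $\zeta_2\ne0$. By (a) we have
$\Phi=\zeta_2\otimes a$ and $\Phi'=\zeta_1\otimes c$. Let $F$ be the symmetric
form with blocks $a,b,c$. Then (b) says that $F(\zeta,\cdot)=0$. Condition (d)
says that $F(v,v)=0$ for all
$v=\langle\zeta_2,\beta\rangle\alpha-\langle\zeta_1,\alpha\rangle\beta$. These
vectors are dense in $\zeta^\perp$, so $F=0$.

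Now assume that $\zeta_2=0$. Then (d) gives $\Phi'=0$. Fix $\beta$ and put
$w=b(\cdot,\beta)$. By (b), $\Phi(\beta)$ annihilates $\zeta_1$ and
$w\perp\zeta_1$. By (c), the form
$\Phi(\beta)-\zeta_1\otimes w-w\otimes\zeta_1$ is a multiple of
$\zeta_1\otimes\zeta_1$. Hence $w=0$ and $\Phi(\beta)=0$. The case $\zeta_1=0$
is symmetric, and the claim is proved.

After the substitution $b=(1+\nabla^*\nabla)^{-1/2}\tilde b$, we have a first
order pseudodifferential operator with injective symbol, which has a left
parametrix. It follows that
\[
\|\Phi\|_1+\|\Phi'\|_1+\|b\|_2\lesssim\sqrt{N_0N}+o(N).
\]
By Lemma~\ref{LmSymmetry} we conclude that $N\lesssim\sqrt{N_0N}+o(N)$.
\end{proof}

\section{Factors with commuting Killing fields}\label{Abelian}

We first solve the linearized problem. The equation in the following lemma says
that the first variation of curvature vanishes on mixed planes,
cf.~\cite{B,BDS}.

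\begin{lemma}\label{LmKernel}
Let $a,b,c$ be the blocks of a divergence free symmetric $2$-tensor in $L^2$.
Assume that $a$ has mean value zero in $y$, that $c$ has mean value zero in
$x$, and that
\[
D_2^2a+D_1^2c-2D_1D_2b=0
\]
in the sense of distributions. Then $a=0$, $c=0$ and
\begin{equation}\label{EqForm}
b=\sum_k\lambda_k\otimes\eta_k+\sum_l\xi_l\otimes\lambda_l',
\end{equation}
where $(\xi_l)$ and $(\eta_k)$ are any bases of $\kk_1$ and $\kk_2$, and the
$\lambda_k$ and $\lambda'_l$ are divergence free vector fields on $M_1$ and
$M_2$.
\end{lemma}

\begin{proof}
We test the equation with $F\otimes\chi g_2$, where $F$ is a smooth divergence
free symmetric $2$-tensor on $M_1$ and $\chi$ is a function on $M_2$. The last
two terms lie in the image of $D_1$ and do not contribute. Thus the function
$\int_{M_1}\langle a,F\rangle$ on $M_2$ is harmonic. It has mean value zero, so
it vanishes. By the Berger--Ebin decomposition, $a=2D_1v$ for an $L^2$ vector
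field $v$ on $M$ tangent to $M_1$. Likewise $c=2D_2v'$.

The distribution $\tilde b=b-d_yv-d_xv'$ satisfies $D_1D_2\tilde b=0$. Hence it
annihilates $V\otimes V'$ whenever the smooth fields $V$ and $V'$ are
orthogonal to $\kk_1$ and $\kk_2$. It therefore has the form \eqref{EqForm}
with distributions $\lambda_k,\lambda'_l$. Adding $\sum f_k(x)\eta_k$ to $v'$
does not change $D_2v'$, and it changes $\lambda_k$ by the gradient of $-f_k$.
The same applies to $v$. So we may assume that the $\lambda_k$ and
$\lambda_l'$ are divergence free.

The given tensor is now the sum of $2D(v+v')$ and the divergence free tensor
with blocks $0,\tilde b,0$. Hence $\dv D(v+v')=0$. It follows that $v+v'$ is a
smooth Killing field, which proves the lemma.
\end{proof}

\begin{proposition}\label{PropTwist}
For every $\Lambda>0$ there is a $C^1$-neighborhood of $G_0$ in which every
metric with $\dv G=0$ and $0\le\sec\le\Lambda$ is a torus twist with
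$B\in\kk_1\otimes\kk_2$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence as in \eqref{EqSeq} with $N>0$. Let $\bar A$ be
the mean value of $A$ in $y$, and $\bar C$ that of $C$ in $x$. By the
Poincar\'e inequality, $\|A-\bar A\|+\|C-\bar C\|\lesssim N$. We pass to a
subsequence such that the $\xi_k$ and $\eta_k$ converge, and such that the
quotients by $N$ of
\[
A-\bar A,\quad C-\bar C,\quad b,\quad\Phi,\quad\Phi',\quad s_k,\quad s_k',\quad T_0
\]
converge weakly in $L^2$. We call the limits of these quotients
$a$, $c$, $\dot b$, $\dot\Phi$, $\dot\Phi'$, $\dot s_k$, $\dot s_k'$ and
$\dot T$. The limits of the Killing fields keep their names. We extend them to
bases of $\kk_1$ and $\kk_2$, setting $\dot s_k=0$ and $\dot s_k'=0$ for the new
indices. By Rellich's theorem and Proposition~\ref{PropEstimate},
\begin{equation}\label{EqNonzero}
(\dot\Phi,\dot\Phi',\dot b,\dot T)\ne0.
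\end{equation}
By \eqref{EqRel} and \eqref{EqSb}, the quotient $\Pi/N$ converges strongly in
$L^2$ to $\dot\Pi=\dot\Phi-2D_1\dot b$. Here and below, the primed statements
hold as well.

We first determine the form of the limit. We have
\[
d_ys_k=\varepsilon_kL_{\xi_k}d_yA,\qquad
\dv_xs_k=-\varepsilon_kL_{\xi_k}\dv_yb,\qquad\int_{M_1}\tr s_k=0.
\]
Since $\varepsilon_k\to0$, the tensor $\dot s_k$ is independent of $y$ and
divergence free, and its trace has mean value zero. Moreover
$\dot\Phi=d_ya+\sum\eta_k\otimes\dot s_k$, so that $D_2\dot\Phi=D_2^2a$ by the
Killing equation. Averaging $\dv_xA=-\dv_yb$ over $M_2$ gives $\dv_x\bar A=0$.
Thus the tensor with blocks $a,\dot b,c$ is divergence free.

Since $K\ge0$ and $N\to0$, Lemma~\ref{LmEnergy} shows that $K/N\to0$ in $L^1$.
Hence \eqref{EqLinK} gives $D_2^2a+D_1^2c-2D_1D_2\dot b=0$. By
Lemma~\ref{LmKernel}, the blocks $a$ and $c$ vanish and $\dot b$ has the form
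\eqref{EqForm}. As $\dot b\perp\kk_1\otimes\kk_2$, we may assume that
$\lambda_k\perp\kk_1$ and $\lambda_l'\perp\kk_2$. We obtain
\begin{equation}\label{EqPiLimit}
\dot\Phi=\sum_k\eta_k\otimes\dot s_k,\qquad
\dot\Pi=\sum_k\eta_k\otimes(\dot s_k-2D_1\lambda_k).
\end{equation}

We now use nonnegative curvature on slightly tilted planes. Let $\varphi$ and
$\varphi'$ be smooth vector fields on $M$, tangent to $M_2$ and $M_1$,
respectively. Put $U=\beta(d_x\varphi)\in TM_1$ and
$U'=\alpha(d_y\varphi')\in TM_2$, and let $\tilde X=X+NU'$ and
$\tilde Y=Y+NU$. Then
\begin{multline*}
0\le g(R(\tilde X,\tilde Y)\tilde Y,\tilde X)\\
=K-2Ng(R(X,Y)X,U)-2Ng(R(Y,X)Y,U')+N^2K_2+O(N^3).
\end{multline*}
The coefficient $K_2$ converges weakly to the sum of the unnormalized
$g_0$-curvatures of the pairs $(\alpha,U)$ and $(\beta,U')$. We apply $\tau$,
integrate, divide by $N^2$ and pass to the limit. The contribution of $K$ is
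given by Lemma~\ref{LmEnergy}. By \eqref{EqLinR}, the second term contributes
\[
\int\langle d_x\tr\dot\Pi-\dv_x\dot\Pi,d_x\varphi\rangle
=\int\big(\langle\dot\Pi,D_1^2\varphi\rangle-\langle\tr\dot\Pi,\tr D_1^2\varphi\rangle\big).
\]
By Bochner's formula, $K_2$ contributes $q(D_1^2\varphi)+q(D_2^2\varphi')$.
Altogether we get
\begin{equation}\label{EqTilt}
q(\dot\Pi-2D_1^2\varphi)+q(\dot\Pi'-2D_2^2\varphi')-3\|\dot T\|^2\ge0.
\end{equation}

Solve $2\Delta f_k=\tr\dot s_k$ with $f_k\in W^{2,2}(M_1)$, put
$\varphi=\sum f_k\eta_k$, and define $\varphi'$ symmetrically. By
approximation, \eqref{EqTilt} holds for these fields. By \eqref{EqPiLimit},
both arguments of $q$ are now trace free. Hence they vanish, and so does
$\dot T$. This means that
\[
\dot s_k=2D_1(\lambda_k+\nabla f_k).
\]
Since $\dot s_k$ is divergence free, it follows that $\dot s_k=0$. Then $f_k$
is constant and $\lambda_k$ is a Killing field, so $\lambda_k=0$. Likewise
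$\dot s_l'=0$ and $\lambda_l'=0$. This contradicts \eqref{EqNonzero}.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{ThmMain}
Let $M_1$ and $M_2$ be closed connected Riemannian manifolds of positive
dimension with vanishing first Betti numbers. Assume that the Killing fields of
$M_1$ commute.
\begin{enumerate}
\item For every $\Lambda>0$ there is $\delta>0$ with the following property. A
closed connected Riemannian manifold of dimension $\dim M_1+\dim M_2$ with
$0\le\sec\le\Lambda$, whose Gromov--Hausdorff distance from $M_1\times M_2$ is
less than $\delta$, is isometric to a torus twist on $M_1\times M_2$.
\item If a sequence of nonnegatively curved metrics $h_j$ on $M_1\times M_2$
converges to the product metric in $C^2$, then there are diffeomorphisms
$\psi_j$, converging to the identity in $C^1$, such that $(\psi_j)_*h_j$ is a
torus twist for all large $j$.
\end{enumerate}
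\end{theorem}

\begin{proof}
Part (2) follows from Lemma~\ref{LmGauge} and Proposition~\ref{PropTwist}. For
(1), consider a sequence of such manifolds converging to $M_1\times M_2$. By
Theorem~\ref{ThmCG} and Lemma~\ref{LmGauge}, its members are eventually
isometric to metrics satisfying \eqref{EqSeq}. By Proposition~\ref{PropTwist},
almost all of these are torus twists.
\end{proof}

\begin{corollary}\label{CorPositive}
Let $M_1$ and $M_2$ be any closed connected Riemannian manifolds of positive
dimension. Assume that $M_1\times M_2$ is a Gromov--Hausdorff limit of closed
connected manifolds of the same dimension with $0\le\sec\le\Lambda$, each of
which has a point where all sectional curvatures are positive. This holds in
particular if the product metric is a $C^2$-limit of positively curved metrics.
Then $\SU(2)$ acts isometrically and nontrivially on both $M_1$ and $M_2$.
\end{corollary}

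\begin{proof}
The approximating manifolds have vanishing first Betti number by Bochner's
theorem. By Theorem~\ref{ThmCG}, so do $M_1$ and $M_2$. By Lemma~\ref{LmK}, a
torus twist has flat planes at every point. Hence Theorem~\ref{ThmMain} shows
that neither $\kk_1$ nor $\kk_2$ is abelian, and a nonabelian compact Lie
algebra contains $\mathfrak{su}(2)$.
\end{proof}

\section{Examples}\label{Examples}

We first show that Theorem~\ref{ThmMain}~(2) characterizes the nonnegatively
curved products to which it applies.

\begin{proposition}\label{PropConverse}
Assume that $g_0$ has nonnegative curvature and that neither $\kk_1$ nor
$\kk_2$ is abelian. Then the conclusion of Theorem~\ref{ThmMain}~(2) fails,
even for a sequence converging in $C^\infty$.
\end{proposition}

\begin{proof}
The group $\SU(2)$ acts isometrically and nontrivially on both factors. Let $m$
be the moment map of the diagonal action. The metrics $h_j$ with inverses
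$G_0+|m|^2/j$ have nonnegative curvature and converge smoothly to $g_0$. Choose
$\alpha\in T^*M_1$ and $\beta\in T^*M_2$ with $m(\alpha)\ne0$ and
$m(\beta)\ne0$. After moving $\alpha$ by an element of $\SU(2)$, we have
$[m(\alpha),m(\beta)]\ne0$. If $\psi_j$ converges to the identity in $C^1$,
then $[m(\psi_j^*\alpha),m(\psi_j^*\beta)]\ne0$ for large $j$. Hence
$K(\alpha,\beta)>0$ for the metric $(\psi_j)_*h_j$. By Lemma~\ref{LmK}, this
metric is not a torus twist.
\end{proof}

Positive curvature is an open condition, so a positively curved metric can
always be perturbed to one without Killing fields. In nonnegative curvature
this is no longer true.

\begin{theorem}\label{ThmStable}
Let $d\ge2$ and $r=\lfloor(d+1)/2\rfloor$. The space of nonnegatively curved
metrics on $S^d\times S^d$, with the $C^2$-topology, contains a nonempty open
subset all of whose members admit an effective isometric action of a torus of
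dimension $2r$.
\end{theorem}

\begin{proof}
Let $M_1=M_2$ be an ellipsoid in $\mathbf R^{d+1}$ which is invariant under a
maximal torus of the rotation group and whose axes are otherwise distinct. It
is positively curved. By the rigidity of closed strictly convex hypersurfaces,
$\kk_1=\kk_2$ is abelian of dimension $r$. Choose bases $(\xi_k)$ of $\kk_1$
and $(\eta_k)$ of $\kk_2$. Let $G_\varepsilon$ have the same diagonal blocks as
$G_0$, and let $B=\varepsilon\sum\xi_k\otimes\eta_k$. Then
$\dv G_\varepsilon=0$.

Fix $\Lambda$ larger than all sectional curvatures of $g_0$. For small
$\varepsilon>0$, the metric $G_\varepsilon^{-1}$ satisfies
$0\le\sec<\Lambda$ by \eqref{EqTwist}, and $G_\varepsilon$ lies in the interior
of the neighborhoods given by Lemma~\ref{LmGauge} and
Proposition~\ref{PropTwist}. Let $g$ be a nonnegatively curved metric
sufficiently $C^2$-close to $G_\varepsilon^{-1}$, and let $\psi$ be as in
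Lemma~\ref{LmGauge}. Then $\psi_*G$ is $C^1$-close to $G_\varepsilon$. Hence
$\psi_*g$ is a torus twist whose mixed block is an element of
$\kk_1\otimes\kk_2$ of rank $r$. It therefore has $2r$ linearly independent
commuting Killing fields.
\end{proof}

\begin{remark}
The assumption on the first Betti numbers in Theorem~\ref{ThmMain} cannot be
dropped. Let $M_1$ be a positively curved $2$-sphere of revolution which is not
round, and let $M_2$ be a circle. Approximate $M_1$ in $C^2$ by metrics without
Killing fields which are invariant under the rotation by $2\pi/j$. The mapping
tori of these rotations converge to $M_1\times M_2$ with bounded nonnegative
curvature. They are not Riemannian products and their isometry groups are
one-dimensional, so they are not torus twists.
\end{remark}

\begin{remark}
Corollary~\ref{CorPositive} reduces the question of Burago and Qiu to products
in which both factors carry an isometric action of $\SU(2)$. By \cite{BQ}, the
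product of two unit $2$-spheres is a limit of positively curved metrics, but
our method does not decide which other such products are. We also do not know
whether Theorem~\ref{ThmMain}~(1) remains true without the upper curvature
bound.
\end{remark}

\end{document}
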